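\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\minram}{minram}
\DeclareMathOperator{\mintype}{mintype}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

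\title{Minimal Inertia in Solvable Extensions of Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite solvable group and $\F_q$ any finite field. We realize $G$ as the Galois group of a geometric extension of $\F_q(t)$ whose inertia groups form the least possible number of conjugacy classes. This is the function field form of Boston's conjecture for solvable groups, with ramified primes counted up to conjugacy of their inertia groups. We also prove that $G$ is the Galois group of an unramified geometric extension of a quadratic extension of $\F_q(t)$. No relation between $q$ and $G$ is assumed. The proofs replace the auxiliary primes of Scholz, Reichardt and Shafarevich by a tower of rational function fields in which $H^1$ becomes infinite while $H^2$ is finite.
\end{abstract}

\maketitle

\section{Introduction}

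Let $K$ be a global field and $G$ a nontrivial finite solvable group. The method of Scholz, Reichardt and Shafarevich (see \cite[Ch.~IX]{NSW}) constructs a Galois extension of $K$ with group $G$ layer by layer. Each layer is paid for with auxiliary ramified primes whose inertia groups lie in that layer. Boston's conjecture \cite{BM} predicts that over $\Q$ the payment is unnecessary: the least number $\minram_\Q(G)$ of ramified primes should be $d(G^{ab})$, where $d$ denotes the minimal number of generators. For nilpotent groups the number of auxiliary primes was bounded by Geyer and Jarden \cite{GJ}, Plans \cite{Plans}, and Markin and Ullom \cite{MU}. For a group of class $c$ with lower central series $\{G_i\}$, and under hypotheses on the number field $K$, the bound of \cite{MU} is
\[ \minram_K(G)\le d(G)+t(K)+\sum_{i=2}^{c-1}d(G_i/G_{i+1}), \]
with $t(K)$ depending only on $K$. Kisilevsky, Neftin and Sonn \cite{KNS} proved the conjecture for nilpotent semiabelian groups. In this paper we take $K=\F_q(t)$ and ask whether the deeper layers of an arbitrary solvable group can be built with no ramification of their own.

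Let $p$ be the characteristic of $\F_q$ and put
\[ \delta(G)=\max\Bigl(1,\ \max_{\ell\ne p}\dim_{\F_\ell}\Hom(G,\Z/\ell)\Bigr). \]
Bary-Soroker, Entin and Fehm \cite[Conjecture 1.4]{BEF} conjecture that $G$ is the group of a geometric extension of $\F_q(t)$ with $\delta(G)$ ramified primes. This makes two demands:
\begin{enumerate}
\item the nontrivial inertia groups form only $\delta(G)$ conjugacy classes;
\item each class occurs over only one prime.
\end{enumerate}
The first already concerns class groups and class field towers. For example, if $G=(\Z/3)^n\rtimes\{\pm1\}$, a tame extension satisfying (1) contains a quadratic field with class group of $3$-rank at least $n$. Over $\Q$ such fields are not known to exist for large $n$.

We settle (1) for all solvable groups and all finite fields. Let $\mintype_q(G)$ be the least number of conjugacy classes of nontrivial inertia groups in a geometric Galois extension of $\F_q(t)$ with group $G$. Theorem \ref{SolvThm} states that
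\[ \mintype_q(G)=\delta(G). \]
The method also gives the following, again for every $q$.
\begin{itemize}
\item Every finite solvable group is the Galois group of an everywhere unramified geometric extension of a quadratic extension of $\F_q(t)$, and likewise with any global function field in place of $\F_q(t)$ (Corollary \ref{QuadCor}). Over $\Q$ this is a folklore conjecture, open even for abelian groups; see \cite{BCG}, \cite{Kon}.
\item A finite solvable group is the group of a tamely ramified geometric extension of $\F_q(t)$ if and only if it has no quotient of order $p$ (Corollary \ref{TameCor}).
\item If $\Gamma$ is the group of a geometric extension of $\F_q(t)$ split at infinity, then every solvable admissible $\Gamma$-group in the sense of Liu, Wood and Zureick-Brown \cite{LWZB} is an unramified Galois group over some $\Gamma$-extension (Theorem \ref{AdmThm}).
\end{itemize}
We do not prove (2) beyond the nilpotent case, and we obtain nothing new over number fields. Remark \ref{LimitRem} explains where the method loses count of the primes.

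When $q$ is prime to $|G|$ and large in terms of $G$, extensions with prescribed inertia can be found, and even counted, by means of Hurwitz spaces \cite{EVW}, \cite{LWZB}, \cite{LL}. That approach does not reach all groups over a fixed field. Over a fixed finite field, Setayesh and Tsimerman \cite{ST} constructed quadratic fields with class groups of unbounded $\ell$-rank, and De Witt \cite{DW} treated the minimal ramification problem for certain nilpotent groups.

The main step is Theorem \ref{SplitThm}: after a substitution $t\mapsto h(t)$, a split embedding problem with kernel an $\ell$-group can be solved without changing the inertia groups. We let $h$ run through the iterates of a Latt\`es map if $\ell\ne p$, and of $t^q-t$ if $\ell=p$. The proof has three steps. In Section 4 we show that in the limit the group of obstructions is finite. In Section 5 we show that the group of unramified classes is infinite, because the orbits of Frobenius on the covering group are short compared with the order of that group. In Section 6 we use the surplus of classes to cancel the obstructions. Section 7 supplies the nilpotent extension from which the induction starts, and Section 8 contains the main theorems.

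Several ideas are borrowed. The cancellation in Section 6 and the reduction to split problems are adapted from Shafarevich \cite[IX.6]{NSW}. Changing the parameter of the line to make room in cohomology is Serre's device \cite{Serre} over $\bar\F_p$. Iwasawa modules with a semilinear Galois action were used by Ellenberg \cite{Ell} to bound ranks in geometric towers, and orbits of Frobenius on a covering group were used by Ulmer \cite{Ulm} to produce large ranks. What is new is that one tower of rational curves can do both jobs, for every coefficient module and with no parity condition.

\section{Covers and Base Change}

Put $k=\F_q$, $q=p^f$, and let $\varphi\in\Gal(\bar k/k)=\hat\Z$ be the Frobenius. A bar denotes extension of scalars to $\bar k$. Let $X$ be a smooth projective geometrically connected curve over $k$ with a finite separable map $\pi:X\to\PP^1$. Write $G_X$ for the absolute Galois group of $k(X)$, and $I_v$ for an inertia group at a closed point $v$. An epimorphism $\rho:G_X\to H$ onto a finite group is \emph{geometric} if it remains onto over $\bar k(X)$. It then corresponds to a geometrically connected Galois cover $D\to X$.

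\begin{defn}
The pair $(X,\rho)$ is a \emph{real $H$-cover} if $\rho$ is geometric and $\infty$ splits completely in $D\to\PP^1$. Its \emph{branch locus} $S$ is that of $D\to\PP^1$. A finite separable map $h:\PP^1\to\PP^1$ over $k$ is \emph{allowed} if $h(\infty)=\infty$ and $h$ is \'etale over $S$. When $\pi$ is the identity we speak of a real $H$-cover of $\PP^1$.
\end{defn}

\begin{lem}\label{BaseLem}
Let $h$ be allowed for a real $H$-cover $(X,\rho)$. Let $X_h$ be the pullback of $X$ by $h$, and $\rho_h$ the restriction of $\rho$. Then $(X_h,\rho_h)$ is a real $H$-cover with branch locus $h^{-1}(S)$. If $w\in X_h$ lies over $v\in X$, then $\rho_h(I_w)$ is conjugate to $\rho(I_v)$.
\end{lem}

\begin{proof}
Two separable covers of $\bar\PP^1$ with disjoint branch loci are linearly disjoint, since the intersection of their Galois closures is unramified. Hence the pullbacks of $X$ and $D$ are geometrically connected. They are smooth because over each point one of the two maps is \'etale, and $\infty$ splits in them because $h(\infty)=\infty$. If $\pi(v)\in S$, then $X_h\to X$ is \'etale at $w$. Otherwise both inertia groups have trivial image.
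\end{proof}

A succession of allowed base changes is again allowed.

All cohomology is \'etale, and sheaves are constructible sheaves of $\F_\ell$-vector spaces unless we say otherwise. The prime $\ell$ may equal $p$. Let $V$ be a smooth geometrically connected curve over $k$, and $\cF$ a sheaf on $V$ of generic rank $r$. The groups $H^i_c(\bar V,\cF)$ are finite and vanish for $i>2$. We have $\dim H^2_c(\bar V,\cF)\le r$, and $H^2_c(\bar V,\cF)=0$ if $\ell=p$ \cite[X.5.2]{SGA4}. There are exact sequences
\begin{equation}\label{HS}
0\to H^{i-1}_c(\bar V,\cF)_\varphi\to H^i_c(V,\cF)\to H^i_c(\bar V,\cF)^\varphi\to0 .
\end{equation}
We say $\cF$ has \emph{no punctual sections} if its stalks inject into the generic stalk. This is preserved by finite pullback and implies $\dim H^0(\bar V,\cF)\le r$. Pullbacks of a sheaf are usually denoted by the same letter.

\section{A Tower of Rational Curves}

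For each prime $\ell$ we fix a group variety $Y$ over $k$, an \'etale isogeny $\nu:Y\to Y$, an automorphism $\iota$ of $Y$, a map $x:Y\to\PP^1$ and a finite set $B\subset\PP^1$ containing $\infty$.

\textbf{Case $\ell\ne p$.} Let $Y$ be the base change to $k$ of an elliptic curve over $\F_p$ with trace of Frobenius zero; one exists by \cite[Theorem 4.1]{Wat}. Let $\nu=[\ell]$ and $\iota=[-1]$. Let $x:Y\to Y/\iota=\PP^1$ be the quotient map, with $x(0)=\infty$, and let $B=x(Y[2])$ be its branch locus. It has at most four geometric points.

\textbf{Case $\ell=p$.} Let $Y=\A^1$, $\nu(u)=u^q-u$, $\iota=1$, let $x$ be the inclusion, and let $B=\{\infty\}$.

In both cases there is a unique $\lambda:\PP^1\to\PP^1$ with $\lambda\circ x=x\circ\nu$. It satisfies $\lambda(\infty)=\infty$ and $\lambda(B)\subset B$, and every iterate $\lambda^n$ is \'etale over $\PP^1\setminus B$.

Let $P_n$ denote $\PP^1$ viewed as a cover of $\PP^1$ by $\lambda^n$, and let $Y_n$ denote $Y$ viewed as a cover of $Y$ by $\nu^n$. For a subscheme $V$ of $\PP^1$ or $Y$, write $V_n$ for its inverse image and
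\[ H^i_c(V_\infty,\cF)=\varinjlim_n H^i_c(V_n,\cF), \]
the limit being taken under pullback. The cover $\bar Y_n\to\bar Y$ is Galois with group $T_n=\ker\nu^n(\bar k)$. Put
\[ T=\varprojlim T_n,\qquad \Lambda_n=\F_\ell[T_n],\qquad \Lambda=\varprojlim\Lambda_n , \]
and let $\m$ denote the augmentation ideal of any of these rings. The action of $\varphi$ is as follows.
\begin{equation}\label{Action}
\begin{aligned}
\ell\ne p:&\quad T\cong\Z_\ell^2,\quad T_n=T/\ell^nT,\quad \varphi^2 \text{ is the scalar } (-p)^f;\\
\ell=p:&\quad T\cong k[[\tau]],\quad T_n=T/\tau^nT,\quad \varphi=1+\tau .
\end{aligned}
\end{equation}
For the second line, note that $\tau=\varphi-1$ acts on $\bar k$ as $\nu$. So it is a nilpotent operator with one-dimensional kernel on the $n$-dimensional $k$-space $T_n$.

\begin{lem}\label{PointLem}
If $Z\subset\PP^1$ is finite and $\cF$ is a sheaf on $Z$, then $H^1(Z_\infty,\cF)$ is finite.
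\end{lem}

\begin{proof}
Consider compatible sequences $z=(z_n)$ of closed points $z_n\in Z_n$, with residue field $k(z)=\bigcup k(z_n)$. If a class is nonzero in the limit, the points of $Z_n$ at which it is nonzero form an inverse system of nonempty finite sets. So $H^1(Z_\infty,\cF)$ injects into $\prod_z H^1(k(z),\cF)$. Each factor is finite, and it vanishes unless $k(z)$ is fixed by an open subgroup of $\Z_\ell\subset\hat\Z$. We show that only finitely many $z$ have this property.

If $\ell=p$ there is just one sequence above $\infty$, which we discard. Represent $z$ by a compatible sequence of geometric points. This has one or two lifts to a sequence $y_n\in Y(\bar k)$ with $\nu(y_{n+1})=y_n$, so the lifts are also fixed by an open subgroup of $\Z_\ell$. Two such fixed sequences with the same $y_0$ differ by an element of $T$ fixed by an open subgroup of $\Z_\ell$. That element is zero by \eqref{Action}. Finally, there are finitely many choices of $y_0$.
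\end{proof}

The next proof is modelled on Chai's rigidity argument for formal groups \cite{Chai}.

\begin{lem}\label{FixedLem}
Let $\ell\ne p$. The subfield of $\operatorname{Frac}\Lambda$ fixed by $\varphi^2$ is $\F_\ell$.
\end{lem}

\begin{proof}
Write $\Lambda=\F_\ell[[X_1,X_2]]$ and $\partial_i=(1+X_i)\,\partial/\partial X_i$. A scalar $c\in\Z_\ell^\times$ acts by $\sigma_c(1+X_i)=(1+X_i)^c$. Let $g=a/b$ be fixed by $\varphi^2$. The $c$ with $\sigma_c(a)b=a\sigma_c(b)$ form a closed subgroup containing $(-p)^f$. This subgroup is infinite, so it contains $c=1+\ell^n$ for all large $n$. For this $c$ we have $\sigma_c(X_i)=X_i+(1+X_i)X_i^{\ell^n}$. With $e_i=b\,\partial_ia-a\,\partial_ib$, Taylor expansion gives
\[ e_1X_1^{\ell^n}+e_2X_2^{\ell^n}\in\m^{2\ell^n}. \]
No monomial of degree less than $2\ell^n$ is divisible by both $X_1^{\ell^n}$ and $X_2^{\ell^n}$. Hence $e_i\in\m^{\ell^n}$ for all large $n$, and so $\partial_1g=\partial_2g=0$. Thus $g$ is an $\ell$-th power, and its $\ell$-th root is again fixed. It follows that $g$ is an $\ell^n$-th power for every $n$. By unique factorization $g$ is zero or a unit. In the latter case it is congruent to a constant modulo every $\m^{\ell^n}$.
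\end{proof}

\section{Finiteness of Obstructions}

\begin{prop}\label{FinProp}
Let $V\subset\PP^1\setminus B$ be a dense open set and $\cF$ a lisse sheaf on $V$. Then $H^2_c(V_\infty,\cF)$ is finite.
\end{prop}

\begin{proof}
\textbf{Step 1: Passage to $Y$.} Put $W=x^{-1}(V)$. If $\ell=p$ then $W=V$. If $\ell\ne p$, the maps $W_n\to V_n$ are torsors under $\langle\iota\rangle$, so $W_n=W\times_VV_n$. If $\cK$ is the kernel of the trace $x_*x^*\cF\to\cF$, we then have an exact sequence
\[ H^2_c(W_\infty,\cF)\to H^2_c(V_\infty,\cF)\to H^3_c(V_\infty,\cK). \]
By \eqref{HS} the last term has dimension at most the rank of $\cK$. So in both cases it suffices to treat $H^2_c(W_\infty,\cF)$.

Put $N_n=H^1_c(\bar W_n,\cF)$, let $M_n$ be its dual, and let $M=\varprojlim M_n$. This is a compact $\Lambda$-module on which $\varphi$ acts semilinearly. By \eqref{HS} it suffices to prove that $(\varinjlim N_n)_\varphi$ is finite, or dually that $M^\varphi$ is finite.

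Since $H^0_c(\bar W_m,\cF)=0$, the Hochschild--Serre spectral sequence for the \'etale Galois cover $\bar W_m\to\bar W_n$ identifies $N_n$ with the invariants of $\ker(T_m\to T_n)$ in $N_m$. Dually
\begin{equation}\label{Control}
M_n=M_m\otimes_{\Lambda_m}\Lambda_n\qquad(m\ge n).
\end{equation}
By Nakayama's lemma $M$ is finitely generated over $\Lambda$.

\textbf{Step 2: The case $\ell\ne p$.} Let $\Pi_W=\pi_1(\bar W)$ and let $L$ be the finite $\Pi_W$-module attached to $\cF^\vee(1)$. Poincar\'e duality and Shapiro's lemma give
\[ M\cong\varprojlim H^1(\Pi_W,L\otimes\Lambda_n)=H^1(\Pi_W,L\otimes\Lambda), \]
where $\Pi_W$ acts on $\Lambda$ through its quotient $T$. For $0\ne a\in\Lambda$, the $a$-torsion of $M$ is therefore a quotient of $H^0(\Pi_W,L\otimes\Lambda/a\Lambda)$. The kernel of the action on $L$ has open image in $T$. So an element of this $H^0$ is killed by $X_1^{\ell^n}$ and $X_2^{\ell^n}$ for some $n$. These are coprime in the factorial ring $\Lambda$, so the element is zero.

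Thus $M$ is torsion free and embeds in the finite-dimensional space $M\otimes\operatorname{Frac}\Lambda$. By Lemma \ref{FixedLem} and the usual shortest relation argument, vectors fixed by $\varphi^2$ which are independent over $\F_\ell$ are independent over $\operatorname{Frac}\Lambda$. Hence $M^\varphi$ is finite.

\textbf{Step 3: The case $\ell=p$.} Now only $H^1_c$ is nonzero over $\bar k$, so the spectral sequence also gives $H^1(T_n,N_n)=0$. As $T_n$ is a $p$-group, $N_n$ and $M_n$ are free over $\Lambda_n$. By \eqref{Control} we may identify $M$ with $\Lambda^r$ and $M_n$ with $\Lambda_n^r$, where $r=\dim M_0$. We show that $M^\varphi\to M_0$ is injective.

Let $\xi=(\xi_n)\in M^\varphi$ have $\xi_0=0$, and fix $n$. Choose $s\ge1$ divisible by $p^n$ such that $\varphi^s$ is trivial on the finite set $M_n$. In coordinates the invariance of $\xi$ reads
\begin{equation}\label{Inv}
\xi=C\,\varphi^s(\xi),
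\end{equation}
where $\varphi^s$ now acts on each coordinate, and $C\in GL_r(\Lambda)$ has image $1$ in $GL_r(\Lambda_n)$.

Let $a:T_n\to\F_p$ be a homomorphism, and let $\partial_a$ be the derivation $[v]\mapsto a(v)[v]$ of $\Lambda_n$. By \eqref{Action}, $\varphi^s-1$ is injective on $T$, and its image is open and contained in $\tau^nT$. So there is a continuous homomorphism $w:T\to\F_p$ with $w(\varphi^sv-v)=a(v_n)$, where $v_n$ is the image of $v$ in $T_n$. Define a ring homomorphism
\[ \theta:\Lambda\to\Lambda_n[\epsilon]/(\epsilon^2),\qquad [v]\mapsto[v_n](1+\epsilon\,w(v)). \]
Then $\theta(\varphi^sy)=\theta(y)+\epsilon\,\partial_ay_n$ for $y\in\Lambda$, and $\theta(C)=1+\epsilon C_a$ for a matrix $C_a$ over $\Lambda_n$. Applying $\theta$ to \eqref{Inv} we find
\[ \partial_a\xi_n=-C_a\xi_n\qquad\text{for every } a. \]
So $\xi_n$ is horizontal for a connection, and we argue as in Cartier descent. Write $\Lambda_n=\F_p[X_1,\dots,X_{nf}]/(X_1^p,\dots,X_{nf}^p)$. The derivations $(1+X_i)\,\partial/\partial X_i$ are among the $\partial_a$. Suppose $\xi_n\in\m^j\Lambda_n^r$ with $j\ge1$. Then all its partial derivatives lie in $\m^j\Lambda_n^r$, so the part of $\xi_n$ of degree $j$ has all partial derivatives zero. Since all exponents are less than $p$, that part is zero. Starting from $\xi_0=0$, induction on $j$ gives $\xi_n=0$.
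\end{proof}

\section{Existence of Unramified Classes}

For $\ell\ne p$ we need an initial supply of classes. It comes from Chebotarev's theorem applied to the Fourier transform.

\begin{lem}\label{FourierLem}
Let $\ell\ne p$. Let $\cG$ be a sheaf on $\PP^1$ with no punctual sections, which is lisse at $\infty$ and not geometrically constant. Put $h_n(u)=u^{q^n}-u$. Then $\dim H^1(\bar\PP^1,h_n^*\cG)^\varphi$ exceeds any given bound for all sufficiently divisible $n$.
\end{lem}

\begin{proof}
Extend the coefficients to $\F=\F_\ell(\mu_p)$, which changes no dimensions. Fix a nontrivial character $\chi:\F_p\to\F^\times$. Let $\cL$ be the rank one sheaf on the $(a,t)$-plane defined by $\chi$ and the torsor $y^p-y=at$. Let $\cR=R^1\mathrm{pr}_{a!}(\cG\otimes\cL)$. This is a constructible sheaf on the $a$-line with stalks $H^1_c(\bar\A^1,\cG\otimes\cL_a)$.

Let $r$ be the generic rank of $\cG$. For $a\ne0$ the Swan conductor of $\cG\otimes\cL_a$ at $\infty$ is $r$. By the Grothendieck--Ogg--Shafarevich formula its Euler characteristic on $\bar\A^1$ is
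\[ -\sum_{t\in\bar k}\bigl(r-\dim\cG_t+\operatorname{Sw}_t\cG\bigr). \]
This is negative, for otherwise $\cG$ would be lisse on $\PP^1$ and hence geometrically constant. So on a dense open set $\cR$ is a nonzero lisse sheaf, with finite monodromy. By Chebotarev's theorem there are infinitely many closed points at which its stalk is nonzero and Frobenius acts trivially. Hence, with $Q=q^n$ and $Z=\Spec k[a]/(a^Q-a)$, the dimension of $H^0(Z,\cR)$ is as large as we wish for $n$ sufficiently divisible.

On $Z\times\A^1$, the substitution $t=u^Q-u$ gives the torsor the section $y=\sum_{j=0}^{nf-1}(au)^{p^j}$. This trivializes $\cL$. Summation over $Z$ and adjunction then give a map
\[ \mathrm{pr}_{t*}(\cL|_{Z\times\A^1})\to h_{n*}\F \]
of sheaves on $\A^1$. It is an isomorphism, since on each geometric fibre the functions $v\mapsto\chi(\operatorname{Tr}_{\F_Q/\F_p}av)$, $a\in\F_Q$, are a basis of the functions on $\F_Q$. Therefore $H^1_c(\bar\A^1,h_n^*\cG)^\varphi=H^0(Z,\cR)$. The map from this group to $H^1(\bar\PP^1,h_n^*\cG)$ has kernel of dimension at most $r$.
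\end{proof}

\begin{lem}\label{GrowthLem}
Let $\cG$ be a sheaf on $\PP^1$ of generic rank $r$ with no punctual sections. Assume one of the following.
\begin{enumerate}
\item $\ell\ne p$ and $\dim H^1(\bar\PP^1,\cG)^\varphi>r(2\ell^4+1)$.
\item $\ell=p$, the sheaf $\cG$ is not geometrically constant, and it is lisse at $\infty$ with $\varphi$ acting trivially on $\cG_\infty$.
\end{enumerate}
Then $\dim H^1(\bar P_n,\cG)^\varphi\to\infty$ as $n\to\infty$.
\end{lem}

\begin{proof}
Put $K^i_n=H^i_c(\bar Y_n,x^*\cG)$. The abelian group $\Delta$ generated by $\varphi$ and $\iota$ acts on it. For a finite $\F_\ell[\Delta]$-module $K$, let $\mu(K)$ be the multiplicity of the trivial module among its composition factors.

\textbf{Step 1: Comparison with $P_n$.} We claim that
\begin{equation}\label{Compare}
\dim H^1(\bar P_n,\cG)^\varphi\ge\dim(K_n^1)^\Delta-5r,
\end{equation}
and that $\mu(K^1_0)>2r\ell^4$ in case (1) and $\mu(K^1_0)\ge1$ in case (2).

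In case (2) both claims follow from the exact sequence
\[ 0\to H^0(\bar P_n,\cG)\to\cG_\infty\to K_n^1\to H^1(\bar P_n,\cG), \]
because $\dim H^0(\bar\PP^1,\cG)<r$.

In case (1) let $\cQ$ and $\cQ'$ be the image and cokernel of $1-\iota$ on the sheaf $x_*x^*\cG$ over $P_n$. The kernel is $\cG$. Since $\cQ\subset x_*x^*\cG$, we have $\dim H^0(\bar P_n,\cQ)\le r$. So $H^1(\bar P_n,\cG)\to K_n^1$ has kernel of dimension at most $r$, which gives the bound on $\mu(K^1_0)$. The sheaf $\cQ'$ agrees with $\cG$ outside $B$ and has stalks of dimension at most $r$ on $B$, so $\dim H^0(\bar P_n,\cQ')\le5r$. Now $1-\iota$ factors as $K^1_n\to H^1(\bar P_n,\cQ)\to K^1_n$, and the second map has kernel of dimension at most $5r$. Hence a subspace of $(K_n^1)^\Delta$ of codimension at most $5r$ is killed by the first map, and so lies in the image of $H^1(\bar P_n,\cG)$. The dimension of the $\varphi$-invariants of a finite module equals that of the coinvariants, so it cannot increase on passing to a quotient. This proves \eqref{Compare}.

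\textbf{Step 2: Many trivial factors.} We have $K_n^i=H^i_c(\bar Y,x^*\cG\otimes\nu^n_*\F_\ell)$. The stalk of $\nu^n_*\F_\ell$ at the origin is $\Lambda_n$, with its natural action of $\Delta$. Filter this sheaf by the powers of $\m$. The geometric monodromy acts through $T_n$, so the graded pieces are the geometrically constant sheaves given by the $\Delta$-modules $\m^j/\m^{j+1}$. The alternating sum of $\mu(H^i_c)$ is additive in short exact sequences, whence
\[ \mu(K_n^1)\ge\sum_i(-1)^{i+1}\mu(K_0^i\otimes\Lambda_n)\ge\mu(K^1_0)\,\mu(\Lambda_n)-(\dim K^0_0+\dim K^2_0)\,|T_n|. \]
Let $\Delta'$ be the prime-to-$\ell$ part of the image of $\Delta$ in $\operatorname{Aut}(T_n)$. Then $\mu(\Lambda_n)=\dim\Lambda_n^{\Delta'}\ge|T_n|/|\Delta'|$. In case (1), $\Delta'$ embeds in $GL_2(\F_\ell)$, so $|\Delta'|\le\ell^4$; also $\dim K^0_0+\dim K^2_0\le2r$. In case (2), $\Delta'=1$ and $K^0_0=K^2_0=0$. In both cases Step 1 gives
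\[ \mu(K_n^1)\ge|T_n|/\ell^4 . \]

\textbf{Step 3: Short Jordan blocks.} Let $L_n$ be least with $\m^{L_n}=0$ in $\Lambda_n$, and let $m_n$ be the order of $\varphi$ on $K^1_0\oplus T_n/\ell T_n$. Since $\m^j/\m^{j+1}$ is a quotient of $(T_n/\ell T_n)^{\otimes j}$, the element $\varphi^{m_n}$ is trivial on each $K^1_0\otimes\m^j/\m^{j+1}$. The filtration of Step 2 then shows that $(\varphi^{m_n}-1)^{L_n}$ kills $K_n^1$. So every Jordan block of $\varphi$ on $K_n^1$ has size at most $m_nL_n$.

As $\Delta$ is abelian, $K_n^1$ has a direct summand $K'$ of dimension $\mu(K^1_n)$ on which $\Delta$ acts unipotently. We get $\dim(K')^\varphi\ge\mu(K_n^1)/(m_nL_n)$. The element $\iota$ is unipotent on this space and $\iota^2=1$, so it fixes a subspace of at least half the dimension. Hence
\[ \dim(K_n^1)^\Delta\ge\frac{|T_n|}{2\ell^4m_nL_n}. \]
In case (1), $|T_n|=\ell^{2n}$, $L_n=2\ell^n-1$ and $m_n$ is bounded. In case (2), $|T_n|=q^n$, $L_n=nf(p-1)+1$ and $m_n=O(n)$ by \eqref{Action}. In both cases the right side tends to infinity, and \eqref{Compare} completes the proof.
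\end{proof}

We apply these lemmas to covers. Let $(X,\rho)$ be a real $H$-cover with $S\cap B=\emptyset$. Then every $\lambda^n$ is allowed. Put
\[ V=\PP^1\setminus(S\cup B),\qquad U=\pi^{-1}(V), \]
and let $X_n$, $D_n$, $U_n$ be the pullbacks by $\lambda^n$. Through $\rho$, a finite $\F_\ell[H]$-module $A$ is a lisse sheaf on $U$. We abbreviate
\[ \mathbf H^i(A)=\varinjlim H^i_c(U_n,A)=H^i_c(V_\infty,\pi_*A). \]
This is an $\F_\ell$-linear functor of $A$, and $\mathbf H^2(A)$ is finite by Proposition \ref{FinProp}.

Let $\Pi_n\subset G_X$ be the absolute Galois group of $\bar k(D_n)$, and $\Pi=\bigcap\Pi_n$. The group $\Pi$ is normal in $G_\infty=\bigcap G_{X_n}$, and $\rho(G_\infty)=H$. A class in $\mathbf H^1(A)$ restricts to a $G_\infty$-equivariant homomorphism $\Pi\to A$. Call a simple module $A$ \emph{good} if $\deg\pi\ge2$ or $H$ acts nontrivially on $A$.

\begin{prop}\label{InfProp}
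Given a real $H$-cover and a prime $\ell$, we can arrange by an allowed base change that $S\cap B=\emptyset$ and that $\mathbf H^1(A)\to\Hom(\Pi,A)$ has infinite image for every good simple $\F_\ell[H]$-module $A$.
\end{prop}

\begin{proof}
For good $A$ put $\cG=\pi_*\eta_*A$, where $\eta$ is the inclusion of the generic point of $X$. This sheaf has no punctual sections and is lisse outside $S$, and $\varphi$ acts trivially on $\cG_\infty$. Its generic rank is $\deg\pi\cdot\dim A$, while $H^0(\bar\PP^1,\cG)=A^H$. So it is not geometrically constant. Its formation commutes with allowed base change, since such a base change is \'etale over $S$.

If $\ell=p$, then $S\cap B=\emptyset$ already and hypothesis (2) of Lemma \ref{GrowthLem} holds. If $\ell\ne p$, first pull back by $g(u)=u+u^{-p}$. This map has derivative $1$ and $g(0)=g(\infty)=\infty$, so it is branched only over $\infty$ and is allowed. Then pull back by the map $h_n$ of Lemma \ref{FourierLem}. Choose $n$ so divisible that the finite points of $B$ lie in $\F_{q^n}$ and that hypothesis (1) of Lemma \ref{GrowthLem} holds for each of the finitely many good $A$. Since $g(h_n(B))=\{\infty\}$, the new branch locus misses $B$.

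By Lemma \ref{GrowthLem} and \eqref{HS}, the dimension of $H^1(P_n,\cG)=H^1(X_n,\eta_*A)$ now tends to infinity. This group consists of the classes in $H^1(G_{X_n},A)$ which vanish on all inertia groups. The kernel of restriction to $\Pi_n$ lies in $H^1(H\times\hat\Z,A)$, a finite group independent of $n$.

Let $c:\Pi_n\to A$ be the restriction of such a class, and suppose $c(\Pi)=0$. Then $c(\Pi_m)=0$ for some $m\ge n$, so $c$ cuts out a subfield $E$ of $\bar k(D_m)$ which is unramified over $\bar k(D_n)$. Over $\bar P_n$ the field $E$ is branched only in $\lambda^{-n}(S)$, which misses $B$ because $\lambda^n(B)\subset B$. Thus $E$ is linearly disjoint from $\bar k(P_m)$ over $\bar k(P_n)$, and
\[ [E:\bar k(P_n)]\le[\bar k(D_m):\bar k(P_m)]=[\bar k(D_n):\bar k(P_n)]. \]
Hence $c=0$. It follows that $H^1(P_\infty,\cG)$ has infinite image in $\Hom(\Pi,A)$.

Finally, with $Z=S\cup B$, we have the exact sequence
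\[ \mathbf H^1(A)\to H^1(P_\infty,\cG)\to H^1(Z_\infty,\cG), \]
whose last term is finite by Lemma \ref{PointLem}.
\end{proof}

\section{Split Case}

\begin{thm}\label{SplitThm}
Let $(X,\rho)$ be a real $H$-cover, $\ell$ any prime, and $F$ a finite $\ell$-group on which $H$ acts. If $\deg\pi=1$, assume $F=[F,H]$. Then there are an allowed map $h$ and a real $(F\rtimes H)$-cover $(X_h,\psi)$ lifting $\rho_h$, such that on every inertia group $\psi$ is conjugate to $\rho_h:G_{X_h}\to H\subset F\rtimes H$.
\end{thm}

\begin{proof}
Make the base change of Proposition \ref{InfProp}. For a finite group $E$ with $H$-action, let $j_!E$ be the sheaf of groups on $X_n$ which is $E$ on $U_n$ and has trivial stalks elsewhere. Put $\mathbf H^1(E)=\varinjlim H^1(X_n,j_!E)$, a pointed set of classes of torsors. For modules this agrees with the earlier notation. Let $1\to A\to E'\to E\to1$ be a central extension of $H$-groups with $A$ killed by $\ell$. It remains exact after applying $j_!$. So by \cite[Ch.~IV]{Gir} there is an exact sequence, functorial in the extension,
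\[ \mathbf H^1(E')\to\mathbf H^1(E)\stackrel{\partial}{\longrightarrow}\mathbf H^2(A). \]
A class in $\mathbf H^1(E)$ gives a homomorphism $\Pi\to E$ up to conjugacy. Call the class \emph{full} if this homomorphism is onto.

Let $F(n)$ be the free product of $n$ copies of $F$, with $H$ acting on each copy. Define its lower $\ell$-central series by $C_1=F(n)$ and $C_{i+1}=C_i^\ell[C_i,F(n)]$. Put
\[ F_i(n)=F(n)/C_{i+1},\qquad A_i(n)=C_i/C_{i+1}. \]
These are finite $\ell$-groups, and $F_1(n)=(F/\Phi(F))^n$, where $\Phi$ denotes the Frattini subgroup. We prove by induction on $i$ that \emph{$\mathbf H^1(F_i(m))$ contains a full class for every $m$.}

\textbf{Step 1: The case $i=1$.} Let $J$ be the radical of the module $F_1(m)$, and write $F_1(m)/J=W_1\oplus\dots\oplus W_s$ with $W_j$ simple. Each $W_j$ is a quotient of $F$, so it is good by hypothesis. Since $\mathbf H^2(J)$ is finite, the image of $\mathbf H^1(F_1(m))$ in $\bigoplus\mathbf H^1(W_j)$ has finite index. It therefore contains $\bigoplus\Sigma_j$, with $\Sigma_j$ of finite index in $\mathbf H^1(W_j)$.

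By Proposition \ref{InfProp}, each $\Sigma_j$ has infinite image in $\Hom(\Pi,W_j)$. Only finitely many homomorphisms vanish on a given open normal subgroup. So we can choose successively $c_j$ in this image which is nonzero on $\bigcap_{j'<j}\ker c_{j'}$. The image of that intersection under $c_j$ is $H$-stable, hence equal to $W_j$. Thus $(c_1,\dots,c_s)$ is onto. It comes from a class in $\mathbf H^1(F_1(m))$, and that class is full by Nakayama's lemma.

\textbf{Step 2: Shrinking maps.} Let $i\ge2$ and $m\ge1$. Put $d=\dim\mathbf H^2(A_i(m))$. Choose $b>(\ell-1)\,i\,d$, put $n=mb$, and divide the $n$ free factors of $F(n)$ into $m$ blocks of size $b$. For $\eps\in\{0,1\}^n$ define an $H$-equivariant homomorphism
\[ \sigma_\eps:F(n)\to F(m) \]
as follows. If $\eps_j=0$, it kills the $j$-th factor. If $\eps_j=1$, it maps the $j$-th factor identically onto the factor of $F(m)$ indexed by the block of $j$.

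The group $A_i(n)$ is spanned by the images of elements each of which lies in the subgroup generated by at most $i$ of the factors. This follows by induction: if elements $y$ span $A_{i-1}(n)$, then $A_i(n)$ is spanned by the $y^\ell$ and the $[y,g]$, with $g$ running through the factors. The image of such an element under $\sigma_\eps$ depends on at most $i$ coordinates of $\eps$. Therefore the induced map $A_i(n)\to A_i(m)$ is given by a multilinear polynomial in $\eps$ of degree at most $i$. The coefficients of this polynomial are integer combinations of its values, so they lie in $\Hom_H(A_i(n),A_i(m))$.

\textbf{Step 3: Cancelling the obstruction.} By induction there is a full class $\xi\in\mathbf H^1(F_{i-1}(n))$. Put
\[ \omega(\eps)=\partial(\sigma_{\eps*}\xi)=\sigma_{\eps*}(\partial\xi)\in\mathbf H^2(A_i(m))\cong\F_\ell^d . \]
By Step 2 and the linearity of $\mathbf H^2$, the map $\omega$ is polynomial of degree at most $i$. Also $\omega(0)=0$.

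Starting from $\eps=0$, we change one block at a time while keeping $\omega(\eps)=0$. In the current block put $\eps_j=z_j^{\ell-1}$ with $z_j\in\F_\ell$, leaving the other coordinates fixed. The condition $\omega=0$ becomes a system of $d$ equations of degree at most $(\ell-1)i$ in $b$ unknowns, and $z=0$ is a solution. By the Chevalley--Warning theorem there is a nonzero solution.

After $m$ steps we have $\omega(\eps)=0$ with $\eps$ nonzero on every block. Then $\sigma_\eps$ is onto, so $\sigma_{\eps*}\xi$ is full, and it lifts to $\mathbf H^1(F_i(m))$. Any lift is full, because $A_i(m)\subset\Phi(F_i(m))$. This completes the induction.

\textbf{Step 4: Conclusion.} For $i$ large, $F_i(1)=F$. So for some $n$ there is a torsor under $j_!F$ on $X_n$ whose class is full. Let $c:G_{X_n}\to F$ be a cocycle for its generic fibre, and put $\psi(g)=c(g)\rho(g)$. Since $\psi(\Pi_n)=F$, this is a geometric epimorphism onto $F\rtimes H$. Both $\psi$ and $\rho$ are unramified on $U_n$. At a point outside $U_n$ the stalk of the torsor has one element, so the torsor is trivial over the henselian local ring. Hence $c$ is a coboundary on the decomposition group, and there $\psi$ is conjugate to $\rho$. This applies in particular above $\infty$, so $(X_n,\psi)$ is real.
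\end{proof}

\section{Nilpotent Groups}

The induction in the next section starts from a nilpotent extension. A statement of the following kind appears in \cite[Theorem 6.9]{DW}; see \cite[Section 3]{BEF} for the status of its proof. We include an argument because we also need $\infty$ to split. It rests on the substitution $t\mapsto t^e$, which Hall \cite{Hall} used to construct twin prime polynomials.

\begin{prop}\label{NilProp}
For every nontrivial finite nilpotent group $H$ there is a real $H$-cover of $\PP^1$ ramified at no more than $\delta(H)$ primes.
\end{prop}

\begin{proof}
Write $H=H_p\times H'$, with $H_p$ a $p$-group and $m=|H'|$ prime to $p$. Put $d=\delta(H)\ge d(H')$. Choose $N$ large with $m(q-1)\mid q^N-1$, and choose distinct monic irreducible polynomials $R_1,\dots,R_d$ of degree $N$ whose roots generate $\F_{q^N}^\times$. If $m$ is even, then $4\mid q^N-1$. So $R_i(t^e)$ is irreducible whenever every prime factor of $e$ divides $m$ \cite[Theorem 3.35]{LN}. Let $U_e\subset\PP^1$ be the complement of these $d$ primes.

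The real cyclotomic function field of conductor $R_i$ is cyclic of degree $(q^N-1)/(q-1)$. It is totally ramified at $R_i$, unramified elsewhere, and split at $\infty$ \cite[Ch.~12]{Ros}. Inside the compositum of these fields we find a real $(H')^{ab}$-cover unramified on $U_1$.

We climb to $H'$ by central Frattini extensions with kernels $\Z/\ell$, $\ell\mid m$. Suppose the current cover is unramified on $U_e$. The obstruction to lifting it lies in $H^2(\pi_1(U_e),\Z/\ell)\subset H^2(U_e,\Z/\ell)$. Consider the Gysin sequence
\[ H^2(\PP^1,\Z/\ell)\to H^2(U_e,\Z/\ell)\to\bigoplus_i H^1\bigl(k[t]/(R_i(t^e)),\Z/\ell(-1)\bigr). \]
Pullback by $t^\ell$ kills the right term, since it replaces each residue field, which contains $\mu_\ell$, by its extension of degree $\ell$. It kills the left term, which injects into $H^2(\bar\PP^1,\Z/\ell)$, since it has degree $\ell$. Hence the allowed map $t^{\ell^2}$ kills the obstruction, and we get a lift unramified on $U_{e\ell^2}$. After twisting by a character of $\Gal(\bar k/k)$ with values in the kernel, the lift is split at $\infty$. It is a geometric epimorphism because the extension is Frattini.

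It remains to treat $H_p$. Let $U'$ be the affine curve obtained by removing from $\PP^1$ one of the final $d$ primes. By Artin--Schreier theory $H^1(U',\Z/p)$ is infinite and $H^2(U',\Z/p)=0$. So there is a geometric epimorphism $\pi_1(U')\to H_p/\Phi(H_p)$, and it lifts step by step to $H_p$. Twisting as before keeps $\infty$ split. As $H_p$ and $H'$ have coprime orders, the product of the two covers is a real $H$-cover.
\end{proof}

\section{Ramification in Solvable Extensions}

The following lemma is standard.

\begin{lem}\label{GroupLem}
Let $G$ be a finite group.
\begin{enumerate}
\item If $N$ is a solvable normal subgroup not contained in $\Phi(G)$, then $G=FH$ for a proper subgroup $H$ and a normal subgroup $F\subset N$ of prime power order.
\item If $G=FH$ with $F$ normal, and the normal closure of $H$ is $G$, then $G=F_0H$ for a normal subgroup $F_0\subset F$ with $F_0=[F_0,H]$.
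\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $F$ minimal among the normal subgroups of $G$ contained in $N$ but not in $\Phi(G)$. Then $F/(F\cap\Phi(G))$ is a chief factor, hence an $\ell$-group for some $\ell$. Let $P$ be a Sylow $\ell$-subgroup of $F$. The Frattini argument gives $G=FN_G(P)=\Phi(G)N_G(P)$, so $P$ is normal. By minimality $F=P$. Take for $H$ a maximal subgroup not containing $F$.

(2) Take $F_0\subset F$ minimal among the normal subgroups with $F_0H=G$. The group $[F_0,H]$ is normal in $G$, and $[F_0,H]H$ is the normal closure of $H$. Hence $[F_0,H]=F_0$.
\end{proof}

If $G=FH$ as in the lemma, then $G$ is a quotient of $F\rtimes H$. So whenever its hypothesis holds, Theorem \ref{SplitThm} turns a real $H$-cover $(X,\rho)$ into a real $G$-cover $(X_h,\psi)$. By Lemma \ref{BaseLem}, $\psi(I_w)$ is then conjugate in $G$ to $\rho(I_v)$ whenever $w$ lies over $v$. We call this \emph{enlarging $H$ to $G$}.

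\begin{thm}\label{SolvThm}
For every finite field $\F_q$ and every nontrivial finite solvable group $G$,
\[ \mintype_q(G)=\delta(G). \]
More precisely, there exist a nilpotent subgroup $H_0\subset G$ with $\Hom(H_0,\Z/\ell)\cong\Hom(G,\Z/\ell)$ for all primes $\ell$, a real $H_0$-cover $\rho$ of $\PP^1$ with at most $\delta(G)$ ramified primes, an allowed map $h$, and a real $G$-cover $\psi$ of $\PP^1$, such that $\psi(I_w)$ is conjugate to $\rho(I_{h(w)})$ for every prime $w$.
\end{thm}

\begin{proof}
In any geometric $G$-extension of $\F_q(t)$ the inertia groups generate $G$. For $\ell\ne p$, each conjugacy class of them has a single cyclic image in $G^{ab}/\ell$. Thus $\mintype_q(G)\ge\delta(G)$. The reverse inequality follows from the precise statement, which we prove by induction on $|G|$.

For nilpotent $G$ it is Proposition \ref{NilProp}. Otherwise $[G,G]\not\subset\Phi(G)$. By Lemma \ref{GroupLem}(1) there is a normal subgroup $F\subset[G,G]$ of prime power order with a proper supplement. Let $H$ be a minimal supplement, so that $H\cap F\subset\Phi(H)$. Then homomorphisms to $\Z/\ell$ from $H$ and from $G$ both factor through $H/(H\cap F)=G/F$. In particular $H\ne1$ and $\delta(H)=\delta(G)$.

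Since $H[G,G]=G$ and $G$ is solvable, the normal closure of $H$ is $G$. By Lemma \ref{GroupLem}(2) we may replace $F$ by a subgroup with $F=[F,H]$. Now apply the induction hypothesis to $H$ and enlarge $H$ to $G$.
\end{proof}

\begin{cor}\label{TameCor}
A finite solvable group $G$ is the Galois group of a tamely ramified geometric extension of $\F_q(t)$ if and only if $G$ has no quotient of order $p$.
\end{cor}

\begin{proof}
A geometric cyclic extension of degree $p$ is ramified, hence wildly ramified. Conversely, if $\Hom(G,\Z/p)=0$, then the nilpotent group $H_0$ of Theorem \ref{SolvThm} has order prime to $p$.
\end{proof}

\begin{thm}\label{UnrThm}
Let $\pi:X\to\PP^1$ be a separable map of degree at least $2$ from a smooth projective geometrically connected curve over $\F_q$, in which $\infty$ splits completely. For every finite solvable group $G$ there is a rational function $h\in\F_q(t)$ such that $X_h$ is smooth and geometrically connected and has a geometrically connected \'etale Galois cover over $\F_q$ with group $G$, split completely above $\infty$.
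\end{thm}

\begin{proof}
We construct by induction on $|G|$ a real $G$-cover $(X_h,\psi)$ with $\psi$ unramified. For $G=1$ take $X$ itself. Otherwise write $G=FH$ by Lemma \ref{GroupLem}(1) with $N=G$, apply the induction hypothesis to $H$, and enlarge $H$ to $G$. Since $\deg\pi\ge2$, no condition on the action of $H$ on $F$ is needed.
\end{proof}

\begin{cor}\label{QuadCor}
Let $K$ be any global function field and $G$ any finite solvable group. Some geometric separable quadratic extension of $K$ has an everywhere unramified geometric Galois extension with group $G$.
\end{cor}

\begin{proof}
For $K=\F_q(t)$ apply Theorem \ref{UnrThm} to the double cover $t=y+y^{-1}$. In general let $\F_q$ be the constant field of $K$. By the Weil bound and Riemann--Roch there is $t\in K$ whose pole divisor is a single prime, of prime degree greater than $\max(p,2|G|)$. Then $K/\F_q(t)$ is separable. For degree reasons it is linearly disjoint, also over $\bar\F_q$, from the extension already constructed. Take the compositum.
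\end{proof}

Following \cite{LWZB}, a finite group $N$ with an action of a finite group $\Gamma$ is \emph{admissible} if $\gcd(|N|,|\Gamma|)=1$ and $N=[N,\Gamma]$. In the next theorem $\Gamma$ need not be solvable, and $|N|$ need not be prime to $q$ or to $q-1$.

\begin{thm}\label{AdmThm}
Let $\rho$ be a real $\Gamma$-cover of $\PP^1$ and $N$ a solvable admissible $\Gamma$-group. There are an allowed map $h$ and a real $(N\rtimes\Gamma)$-cover of $\PP^1$ which lifts $\rho_h$ and is unramified over the $\Gamma$-extension defined by $\rho_h$.
\end{thm}

\begin{proof}
Use induction on $|N|$. Let $N\ne1$ and $G=N\rtimes\Gamma$. The normal closure of $\Gamma$ is $G$. Since $N$ has a complement, $N\not\subset\Phi(G)$. So Lemma \ref{GroupLem}(1) gives a normal subgroup $F\subset N$ of prime power order with a proper supplement. By the Schur--Zassenhaus theorem a conjugate of this supplement contains $\Gamma$.

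Let $H$ be minimal among the supplements of $F$ containing $\Gamma$. The normal closure of $\Gamma$ in $H$ maps onto $G/F$, so it equals $H$. Thus $H=N_1\rtimes\Gamma$, where $N_1=H\cap N$ is admissible and smaller than $N$. By Lemma \ref{GroupLem}(2) we may assume $F=[F,H]$. Apply the induction hypothesis to $N_1$ and enlarge $H$ to $G$. The inertia groups still meet $N$ trivially.
\end{proof}

\begin{rem}\label{LimitRem}
The ramified primes in Theorem \ref{SolvThm} are the primes lying over $\delta(G)$ primes under $h$, and these fibres are in general reducible. For $\ell\ne p$, a geometric fibre of $\lambda^n$ outside $B$ has $\ell^{2n}$ points, while the orbits of Frobenius on it have length $O(\ell^n)$. The same shortness of orbits produces the classes of Lemma \ref{GrowthLem}. In the Kummer tower of Section 7 the ramified primes stay inert, but there the count of Lemma \ref{GrowthLem} gives no growth. To obtain the full conjecture of \cite{BEF} for solvable groups by this route, one would need another source of unramified classes.
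\end{rem}

\end{document}
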